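\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\newcommand{\HH}{\mathbb H}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Determination of Maass forms from a nodal arc]{On determination of a Maass form and its lattice\\ from one arc of the nodal line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that an arbitrarily short non-geodesic arc of the nodal line of a Maass cusp form determines the form up to a scalar, among the cusp forms of all eigenvalues for all lattices in $PSL(2,\mathbb R)$. In particular the arc determines the lattice up to commensurability.
\end{abstract}

\maketitle

\section{Introduction}
\label{intro}

The question of how much the zeros of eigenfunctions remember has been studied in several settings. McLaughlin \cite{M} recovered a Sturm-Liouville potential, up to a constant, from nodal points, and Hald and McLaughlin \cite{HM} recovered a potential on a rectangle from nodal lines. In these results the domain is given, and the data come from infinitely many eigenfunctions.

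A related question is whether different eigenfunctions can have a nodal curve in common. Bourgain and Rudnick \cite{BR} proved that an analytic arc on the square torus lies on the nodal lines of eigenfunctions with arbitrarily large eigenvalue only when it is part of a closed geodesic. Toth and Zelditch \cite{TZ} asked whether such arcs have to be geodesic in general, and Wu and Xiao \cite{WX} recently found an analytic surface where this fails. For even Hecke-Maass forms on the modular surface, Ghosh, Reznikov and Sarnak \cite{GRS} suggested a lower bound for the restriction to any fixed analytic arc. They pointed out, as a consequence which is already strong, that the arc could not lie on the nodal line once the eigenvalue is large. They proved this consequence for geodesics and horocycles. Closed horocycles and geodesic circles on other hyperbolic surfaces were treated by Jung \cite{J}, and geodesics by Judge and Mondal \cite{JM}.

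In this paper we solve the inverse nodal problem for hyperbolic surfaces of finite area, with one arc of one eigenfunction as the data and with the surface unknown. By a \emph{Maass form} for a lattice $\Gamma\subset PSL(2,\mathbb R)$ we mean a non-zero, real-valued, $\Gamma$-invariant solution of $\Delta u+\lambda u=0$ on the upper half plane $\HH$, with $\lambda>0$, whose constant term vanishes at every cusp. The last condition is empty if $\Gamma$ is cocompact. An \emph{arc} is the image of a non-degenerate interval under a regular real-analytic map.

\begin{theorem}
\label{mthm}
Let $u_1$, $u_2$ be Maass forms for arbitrary lattices $\Gamma_1$, $\Gamma_2$, with eigenvalues $\lambda_1$, $\lambda_2$. Suppose that both vanish on an arc $\sigma\subset\HH$ which is not contained in a geodesic. Then $u_1$ is a constant multiple of $u_2$. Consequently $\lambda_1=\lambda_2$, and $\Gamma_1\cap\Gamma_2$ has finite index in $\Gamma_1$ and in $\Gamma_2$.
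\end{theorem}

We may compose $u_2$ with any isometry, so it is enough that the two forms have \emph{congruent} nodal arcs. Thus the geodesic curvature along a short piece of the nodal line, if it is not identically zero, determines the form, the eigenvalue and the commensurability class of the surface. Geodesics have to be excluded, since all odd forms for the modular group vanish on the imaginary axis. For this group the theorem gives the following.

\begin{corollary}
\label{cor}
If two linearly independent Maass forms for $PSL(2,\mathbb Z)$ vanish on a common arc, then the arc is fixed pointwise by a reflection in $PGL(2,\mathbb Z)$. On any given arc at most one even Maass form vanishes, up to scalars.
\end{corollary}

This proves the statement on nodal lines predicted in \cite{GRS} for every arc, with at most one exceptional form in place of finitely many. It does not give their quantitative lower bound. Hecke operators play no role in the proof.

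As in \cite{BR} and \cite{TZ}, we begin by complexifying the arc. We then follow the complex curve to the boundary of the crown domain, to which all eigenfunctions extend \cite{KS}. There we magnify it along recurrent orbits, in the manner familiar from rigidity theorems for M\"obius groups (see \cite{T}). The theorems of Ratner \cite{R} and Shah \cite{S} allow us to do this for two unrelated lattices at once. The ends of the curve which run into a cusp are controlled by means of the Stokes phenomenon for the $K$-Bessel function.

\section{Preliminaries}
\label{prelim}

Put $G=PSL(2,\mathbb R)$, $\partial\HH=\mathbb R\cup\{\infty\}$ and $r(z)=-\bar z$. We write $d$ for the hyperbolic distance and $D(z,\rho)$ for an open hyperbolic disc. For $z=x+iy\in\HH$ let $p_z\in G$ be the map $\zeta\mapsto x+y\zeta$. It fixes $\infty$ and sends $i$ to $z$.

A Maass form $u$ is bounded and tends to zero in the cusps. The group of isometries $h$ with $u\circ h=\pm u$ is discrete. Indeed it is closed and its Lie algebra is normalized by a lattice. By the Borel density theorem this algebra is $0$ or $\mathfrak{sl}_2(\mathbb R)$, and the latter would make $u$ constant.

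Let $G$ act diagonally on the right on $X=\Gamma_1\backslash G\times\Gamma_2\backslash G$. By Ratner's theorem \cite{R} the closure of an orbit $\xi G$ is a homogeneous space of finite volume. Shah \cite{S} proved that the translates of any open piece of the expanding horocycle through $\xi$, along any sequence of integer times tending to infinity, have dense union in this space. We use this in the following form.

\begin{lemma}
\label{shah}
Let $\xi\in X$, $\xi_*\in\xi G$, and let $I\subset\mathbb R$ be a non-empty open interval. There are points $z_k=x_k+iy_k$ with $x_k\in I$, $y_k\to0$ and $\xi p_{z_k}\to\xi_*$.
\end{lemma}

Let $\Xi=\HH\times\HH$. We denote its points by $(z,z')$, with imaginary parts $y$, $y'$, and we give it the complex structure in which $z$ and $w=\overline{z'}$ are holomorphic. Distances in $\Xi$ are measured by the maximum of the two hyperbolic distances. Every solution of $\Delta u+\lambda u=0$ on $\HH$ has a unique holomorphic extension $U$ to $\Xi$ with $U(z,z)=u(z)$ (see \cite{KS}). It satisfies
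\begin{align}
\label{pde}
(z-w)^2\,\partial_z\partial_wU=\lambda U.
\end{align}
By uniqueness, the extension of $u\circ g$ is $U(gz,gz')$ if $g\in G$, and $U(gz',gz)$ if $g$ is an orientation reversing isometry. For real $u$ we have $U(z',z)=\overline{U(z,z')}$.

Suppose that $|u|\leq1$. Since $|z-w|^2=4yy'\cosh^2(d(z,z')/2)$, equation \eqref{pde} gives $yy'|\partial_z\partial_wU|\leq\lambda|U|e^{-d(z,z')}$. Fix a geodesic segment, and let $m(s)$ be the maximum of $y|\partial_zU|+y'|\partial_wU|$ over pairs of its points at distance at most $s$. Interior elliptic estimates give $m(0)\ll1$. Integrating from the diagonal we get
$$
m(s)\leq m(0)+2\lambda\int_0^s\bigl(1+\rho\,m(\rho)\bigr)e^{-\rho}\,\mathrm d\rho .
$$
So Gronwall's inequality yields, with constants depending only on $\lambda$,
\begin{align}
\label{lip}
y|\partial_zU|+y'|\partial_wU|\ll1,\qquad U\ll1+d(z,z')\leq\log\frac{e|z-w|^2}{yy'}.
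\end{align}

Set $\phi_u(z,z')=\partial_zU(z,z')$. For $z$ in a compact set and $|z'|$ bounded, \eqref{pde} and \eqref{lip} give $\partial_w\phi_u\ll\log(2+1/y')$. Hence $\phi_u$ is H\"older continuous in $z'$ up to the real axis, uniformly in $u$. A rotation gives the same near $\infty$. Thus $\phi_u$ extends continuously to $\HH\times(\HH\cup\partial\HH)$. The extension is holomorphic in $z$, and
$$
\phi_{u\circ g}(z,z')=\phi_u(gz,gz')\,\frac{\mathrm d(gz)}{\mathrm dz}\qquad(g\in G).
$$
If uniformly bounded solutions $u_k$ converge locally uniformly to $u$, then by Montel's theorem and equicontinuity $\phi_{u_k}\to\phi_u$ locally uniformly on $\HH\times(\HH\cup\partial\HH)$.

We will often use the following consequence. Let $u$ be real and bounded, and let $g_k,g_k'\in G$ satisfy
$$
u\circ g_k\to v,\quad u\circ g_k'\to\tilde v,\quad g_k^{-1}g_k'i\to b\in\partial\HH,\quad g_k'^{-1}g_ki\to\tilde b\in\partial\HH.
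$$
If $U(g_ki,g_k'i)$ is bounded, then along a subsequence we have, locally uniformly,
\begin{align}
\label{split}
U(g_kz,g_k'z')\longrightarrow f(z)+\overline{\tilde f(z')},\qquad f'=\phi_v(\cdot,b),\quad\tilde f'=\phi_{\tilde v}(\cdot,\tilde b).
\end{align}

Write $\lambda=\frac14+\tau^2$ and $W(t)=(t/\pi)^{1/2}e^{t/2}K_{i\tau}(t/2)$. For $|\arg t|\leq5\pi/4$ and $|t|\to\infty$ we have (see \cite[Ch.~7]{O})
\begin{align}
\label{asym}
W(t)\sim\sum_{k\geq0}\frac{(-t)^{-k}}{k!}\prod_{m=0}^{k-1}(m^2+m+\lambda)=1-\frac\lambda t+\dots
\end{align}
None of these coefficients is zero. The identity $K_\mu(se^{i\pi})+K_\mu(se^{-i\pi})=2\cos(\pi\mu)K_\mu(s)$ gives
\begin{align}
\label{stokes}
W(se^{i\pi})-W(se^{-i\pi})=2i\cosh(\pi\tau)\,e^{-s}W(s)\qquad(s>0),
\end{align}
and $\cosh\pi\tau>0$ as $\lambda>0$. For $\nu>0$ the extension of the Fourier mode $e^{i\nu z}W(2\nu y)$ is $e^{i\nu z}W(\nu t)$, where from now on $t=-i(z-w)$.

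\begin{lemma}
\label{nonzero}
Let $u\neq0$ be a bounded real solution with $\lambda>0$. Then $\phi_u(\cdot,b)\not\equiv0$ for every $b\in\partial\HH$, and $U(z_0,\cdot)\not\equiv0$ for every $z_0\in\HH$.
\end{lemma}

\begin{proof}
We may take $b=\infty$. Suppose that $\phi_u(\cdot,\infty)=0$. Convolve $u$ in $x$ with a Schwartz function whose spectrum is a compact subset of $(0,\infty)$. We get a bounded solution $v$ with $\phi_v(\cdot,\infty)=0$. The Fourier transform of $v$ in $x$ solves Bessel's equation in $y$, and the growing solution is absent because $v$ and $y\partial_yv$ are bounded. So the extension of $v$ is $\int c(\nu)e^{i\nu z}W(\nu t)\,\mathrm d\nu$ for a compactly supported distribution $c$ on $(0,\infty)$. By \eqref{asym} we have $\phi_v(z,\infty)=\int i\nu c(\nu)e^{i\nu z}\,\mathrm d\nu$, and therefore $c=0$. As $u$ is real, its spectrum in $x$ is contained in $\{0\}$. Thus $u$ depends only on $y$, and no such non-zero solution is bounded.

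If $U(z_0,\cdot)=0$ then also $U(\cdot,z_0)=0$. Now \eqref{pde} shows inductively that all Taylor coefficients of $U$ at $(z_0,z_0)$ vanish.
\end{proof}

A \emph{curve} will mean a non-empty closed analytic subset of $\Xi$ of pure dimension one. The graph of an orientation reversing isometry is an example. Closed sets are said to converge if their distance functions converge locally uniformly. Suppose that holomorphic functions $F_k$ converge locally uniformly to $F\not\equiv0$, and that $F_k$ vanishes on a curve $Y_k$ which meets a fixed compact set. Then the areas of the $Y_k$ are locally bounded, so by Bishop's theorem \cite{B} a subsequence converges to a curve on which $F$ vanishes.

\begin{lemma}
\label{proper}
Let $Y$ be a curve whose first projection is proper, and let $R>0$. The set of $z$ for which there is $(z,z')\in Y$ with $d(z,z')\leq R$ accumulates at only finitely many points of $\partial\HH$.
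\end{lemma}

\begin{proof}
Use the disc model. The projection is a finite branched covering. Hence the sum $\Pi(z)$ of $\operatorname{Re}\,(1-z\overline{z'})^{-1}$ over the fibre above $z$, with multiplicities, is a positive harmonic function. On the set in question $\Pi(z)\gg_R(1-|z|)^{-1}$. If $\mu$ is the Herglotz measure of $\Pi$, then $\limsup_{z\to b}(1-|z|)\Pi(z)\leq2\mu(\{b\})$. So every accumulation point is an atom of mass $\gg_R1$ of the finite measure $\mu$.
\end{proof}

\section{Proof of Theorem \ref{mthm}}
\label{pot}

Let $u_1$, $u_2$ be \emph{linearly independent} Maass forms for $\Gamma_1$, $\Gamma_2$. Let $U_j$ be their extensions, put $\phi_j=\phi_{u_j}$, and let $\xi_0\in X$ be the identity coset. In the statements below $C$ denotes an irreducible curve on which both $U_1$ and $U_2$ vanish. We will show that $C$ is the graph of an isometry. The first step says that the two coordinates of a point of $C$ can only enter the cusps together.

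\begin{proposition}
\label{p1}
For $j=1,2$ and every compact $K\subset\Gamma_j\backslash\HH$ there is a compact $K'\subset\Gamma_j\backslash\HH$ with the following property. If $(z,z')\in C$ and one of $z$, $z'$ lies over $K$, then the other lies over $K'$.
\end{proposition}

The second step separates the two forms at the boundary. It does not involve $C$.

\begin{proposition}
\label{p2}
The points $b\in\partial\HH$ for which $\phi_1(\cdot,b)$ and $\phi_2(\cdot,b)$ have no common zero in $\HH$ are dense. For at least one of them $\phi_1(\cdot,b)$ has a zero.
\end{proposition}

With these two results we will show that $C$ comes close to the graphs of some symmetries of $u_1$, and then that it coincides with one of them.

\begin{proposition}
\label{p3}
There are $g_k\in G$ and orientation reversing isometries $h_k$ with $u_1\circ h_k=-u_1$, such that $\xi_0g_k$ converges in $X$, the isometries $m_k=g_k^{-1}h_kg_k$ satisfy $m_k^{\pm1}i\to\infty\in\partial\HH$, and
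$$
\dist\bigl((g_kz,h_kg_kz),C\bigr)\longrightarrow0
$$
locally uniformly for $z\in\HH$.
\end{proposition}

\begin{proposition}
\label{p4}
For any such sequence, $C$ is the graph of $h_k$ for all large $k$.
\end{proposition}

Let us deduce the theorem. Suppose that linearly independent forms $u_1$, $u_2$ vanish on an arc $\sigma(s)$. For complex $s$ near a point of the parameter interval, the points $(\sigma(s),\sigma(\bar s))$ form a holomorphic disc in $\Xi$ on which $U_1$ and $U_2$ vanish. Let $C$ be the irreducible component of $\{U_1=0\}$ containing this disc. Then $U_2$ vanishes on $C$, so $C$ is the graph of an orientation reversing isometry $h$. This isometry fixes a subarc of $\sigma$ pointwise. Hence $h$ is the reflection in a geodesic, which contains $\sigma$ by analyticity. This proves the first assertion of Theorem \ref{mthm}. If $u_1$ and $u_2$ are proportional, then both lattices have finite index in the discrete group preserving $u_1$, and the remaining assertions follow.

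In the situation of Corollary \ref{cor} the arc therefore lies on a geodesic. Let $h$ be the reflection in it. For either form $u$, the function $u+u\circ h$ has zero Cauchy data on the arc, so $u\circ h=-u$. Thus $h$ and $PSL(2,\mathbb Z)$ generate a discrete group. Since $PSL(2,\mathbb Z)$ is a maximal Fuchsian group, $h$ belongs to its normalizer $PGL(2,\mathbb Z)$. An even form is invariant under $PGL(2,\mathbb Z)$, so it cannot be odd under $h$. (This treatment of geodesics is that of \cite[\S2.2]{GRS}.) The corollary follows.

\section{Ends of the curve in a cusp}
\label{cusp}

We prove Proposition \ref{p1} by contradiction. By symmetry we may suppose that there are $(z_k,z_k')\in C$ with $z_k$ over a compact subset of $\Gamma_1\backslash\HH$, while $z_k'$ leaves every compact subset of this surface.

If $\infty$ is a cusp of $\Gamma_j$, the Fourier expansion of $u_j$ gives $U_j=A_j+B_j$, where
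\begin{align*}
A_j(z,t)&=\sum_{\nu}c_j(\nu)e^{i\nu z}W_j(\nu t),&
B_j(z,t)&=\sum_{\nu}\overline{c_j(\nu)}\,e^{-i\nu z}e^{-\nu t}W_j(\nu t).
\end{align*}
Here $W_j$ is the function $W$ for $\lambda_j=\frac14+\tau_j^2$, and $\nu$ runs over the positive multiples of a number depending on $j$. The standard mean square bound \cite[Theorem 3.2]{I} reads $\sum_{\nu\leq N}\nu|c_j(\nu)|^2\ll N$, and it implies $\sum|c_j(\nu)|/\nu<\infty$. So by \eqref{asym}
\begin{align}
\label{osc}
U_j(z,z')=a_j(z)+O(1/y'),\qquad a_j(z)=\sum_\nu c_j(\nu)e^{i\nu z}\not\equiv0,
\end{align}
uniformly for $z\in\HH$ and $y'\geq1$.

Pass to a subsequence and choose $\gamma_k\in\Gamma_1$ with $\gamma_kz_k\to z_*\in\HH$ and $\gamma_kz_k'\to b\in\partial\HH$. Then $U_1(\cdot,\gamma_kz_k')$ converges to a primitive of $\phi_1(\cdot,b)$. By Lemma \ref{nonzero} there is a disc $D_*$ about $z_*$ on whose boundary this primitive has no zero. Apply \eqref{osc} at each of the finitely many cusps of $\Gamma_1\backslash\HH$. For large $k$ we find an open horoball $\mathcal H\ni\gamma_kz_k'$, based at a cusp, such that $U_1\neq0$ on $\partial D_*\times\mathcal H$. The part of $\gamma_kC$ in $D_*\times\mathcal H$ is non-empty and proper over $\mathcal H$, so it projects onto $\mathcal H$.

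Thus on $C$ the point $z'$ can tend to a cusp of $\Gamma_1$ along a geodesic while $z$ stays in a compact subset of $\HH$. Conjugating both lattices, we put this cusp at $\infty$. Let $z_0$ be a limit point of these $z$. Then $a_1(z_0)=0$. Let $D$ be a small disc about $z_0$ whose closure contains no other zero of $a_1$. The same argument shows that for large $R$ the part of $C$ in $D\times\{y'>R\}$ projects onto $\{y'>R\}$, and on it $z\to z_0$ as $y'\to\infty$. By \eqref{lip} it follows that $U_2(z',z_0)\to0$ as $y'\to\infty$.

This forces $\infty$ to be a cusp of $\Gamma_2$ too. Otherwise the vertical ray returns to a compact subset of $\Gamma_2\backslash\HH$, so $u_2\circ p_{iy_k}\to v\neq0$ for some $y_k\to\infty$. Differentiating $U_2(y_kz,z_0)\to0$ we would get $\phi_v(\cdot,0)=0$, contrary to Lemma \ref{nonzero}. We shrink $D$ so that $z_0$ is the only zero of $a_1a_2$ in $\overline D$, and we use $(z,t)$ as coordinates.

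The functions $A_j$ continue holomorphically in $t$ to the sector
$$
\mathcal S=\{|t|>R,\ |\arg t|<5\pi/4\}
$$
on the surface of the logarithm. There they have asymptotic expansions $\hat A_j$ in powers of $1/t$, uniformly for $z$ near $\overline D$. We will call a quantity \emph{negligible} if it is $O(e^{-\delta|t|})$ for some $\delta>0$, and write $P\approx Q$ if $P/Q-1$ is negligible. We need three facts.

(a) \emph{A bounded holomorphic function on $\mathcal S$ which is negligible on one of the rays $\arg t=0,\pm\pi$ vanishes identically.} This is the Phragm\'en-Lindel\"of principle. In the variable $t^{2/5}$ the function is bounded on a half plane and decays faster than any exponential on an interior ray.

(b) \emph{The formal series $\hat A_j(z_0,t)$ is not zero.} Otherwise \eqref{asym} gives $\sum_\nu c_j(\nu)e^{i\nu z_0}\nu^{-k}=0$ for all $k\geq0$. This is impossible, since for large $k$ the first non-zero term dominates.

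(c) \emph{For $R$ large, the zeros of $A_j(\cdot,t)$ in $D$ are given by finitely many holomorphic functions $\alpha(t)$ on $\mathcal S$, which tend to $z_0$. Their mutual distances, and the values $|\partial_zA_j(\alpha(t),t)|$, are at least $|t|^{-M}$ for some $M$.} To see this, note that in our coordinates \eqref{pde} becomes
\begin{align}
\label{pde2}
(\partial_t^2+i\partial_t\partial_z)A+\lambda t^{-2}A=0.
\end{align}
It is satisfied by $A_j$ and by $\hat A_j$, with $\lambda=\lambda_j$. If a solution vanishes to exact order $m\geq2$ along $z=\alpha(t)$, then the coefficient of $(z-\alpha)^{m-2}$ in \eqref{pde2} gives
\begin{align}
\label{char}
\alpha'(\alpha'-i)=0.
\end{align}
So a multiple zero of $\hat A_j$ which is a Puiseux series in $1/t$ with constant term $z_0$ would be equal to $z_0$, contrary to (b). The coefficients of the Weierstrass polynomial of $A_j(\cdot,t)$ on $D$ are computed from contour integrals. Hence they have asymptotic expansions, namely the coefficients of the Weierstrass polynomial of $\hat A_j$. The discriminant therefore has a non-zero expansion, and (c) follows.

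By (c) and Taylor's formula, if $z\in D$ and $A_j(z,t)$ is non-zero and negligible, then there is exactly one of these zeros $\alpha$ for which $z-\alpha(t)$ is negligible, and
\begin{align}
\label{newton}
z-\alpha(t)\approx\frac{A_j(z,t)}{\partial_zA_j(\alpha(t),t)}.
\end{align}

We first use this on the positive axis. The part of $C$ with $z\in D$ and $\operatorname{Re}t>R$ is a finite branched covering of a half plane. So there is a continuous path $(z(t),t)$ in $C$, defined for large real $t$. Let $\nu_j$ be the least frequency with $c_j(\nu_j)\neq0$, and write $c_j=c_j(\nu_j)$. Then
$$
A_j(z(t),t)=-B_j(z(t),t)\approx-\bar c_j\,e^{-i\nu_jz(t)}e^{-\nu_jt}W_j(\nu_jt).
$$
Thus $z(t)-\alpha_j(t)$ is negligible for a zero $\alpha_j$ of $A_j$, and by continuity the choice of $\alpha_j$ does not depend on $t$. By (a) we have $\alpha_1=\alpha_2$. Call this function $\alpha$, and put $e_j(t)=\partial_zA_j(\alpha(t),t)$. The left side of \eqref{newton} is now the same for $j=1,2$. Comparing the right sides we get first $\nu_1=\nu_2=:\nu_0$, and then, by (a) again,
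\begin{align}
\label{exact}
\bar c_1W_1(\nu_0t)\,e_2(t)=\bar c_2W_2(\nu_0t)\,e_1(t)\qquad(t\in\mathcal S).
\end{align}

Next we go to the negative axis. Put $t_\pm=se^{\pm i\pi}$ with $s$ large. By \eqref{stokes}, uniformly for $z\in D$,
\begin{align}
\label{jump}
A_j(z,t_+)-A_j(z,t_-)\approx2i\cosh(\pi\tau_j)\,c_je^{i\nu_0z}e^{-\nu_0s}W_j(\nu_0s).
\end{align}
In particular $A_j(\alpha(t_+),t_-)$ is negligible. So $\alpha(t_+)-\beta_j(t_-)$ is negligible for some zero $\beta_j$ of $A_j$, and as before $\beta_1=\beta_2=:\beta$. Now apply \eqref{newton} at $t_+$ with $z=\beta(t_-)$, and evaluate $A_j(z,t_+)$ by \eqref{jump}. We find that
$$
\cosh(\pi\tau_1)\frac{c_1W_1(\nu_0s)}{e_1(t_+)}\approx\cosh(\pi\tau_2)\frac{c_2W_2(\nu_0s)}{e_2(t_+)}.
$$
Together with \eqref{exact} this shows that the two quantities
$$
\cosh(\pi\tau_j)\frac{c_j}{\bar c_j}\,\frac{W_j(\nu_0s)}{W_j(\nu_0t_+)}=\cosh(\pi\tau_j)\frac{c_j}{\bar c_j}\left(1-\frac{2\lambda_j}{\nu_0s}+O(s^{-2})\right),\qquad j=1,2,
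$$
differ negligibly. Hence $\lambda_1=\lambda_2$, and $\kappa=c_1/c_2$ is real. By \eqref{exact} we get $e_1=\kappa e_2$.

So $A_1-\kappa A_2$ is a solution of \eqref{pde2} which vanishes to order at least two along $z=\alpha(t)$. If it is not identically zero then \eqref{char} gives $\alpha\equiv z_0$, contrary to (b). Therefore $A_1=\kappa A_2$, and letting $t\to\infty$ we get $a_1=\kappa a_2$. This means that $u_1=\kappa u_2$, and the contradiction proves Proposition \ref{p1}.

\section{Common zeros at the boundary}
\label{zeros}

We turn to Proposition \ref{p2}. Suppose that $\phi_1(\cdot,b)$ and $\phi_2(\cdot,b)$ have a common zero for all $b$ in an interval $J\subset\mathbb R$. By Baire's theorem we may shrink $J$ so that such a zero can be found in a fixed disc $D$. Let $\Omega$ be the half disc in the lower $w$-plane with diameter $J$. By Lemma \ref{nonzero}, after enlarging $D$ and shrinking $J$, the function $\phi_1\phi_2$ does not vanish for $z\in\partial D$, $w\in\overline\Omega$.

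The Weierstrass polynomials of $\phi_1$ and $\phi_2$ on $D$ have coefficients which are holomorphic on $\Omega$ and continuous on $\overline\Omega$. A function of this kind which vanishes on a subinterval of $J$ is identically zero. In particular their resultant is zero. The number of distinct roots of their product is maximal away from the zeros of a non-zero function of this kind, namely a subresultant. So after shrinking $J$ again the distinct roots are functions of this kind too, and one of them, say $\zeta(w)$, is a common root.

Put $\Psi_j(w)=U_j(\zeta(w),\bar w)$, $q_j(w)=\partial_z\phi_j(\zeta(w),\bar w)$ and $L=\log(2+1/|\operatorname{Im}w|)$. By \eqref{lip} we have $\Psi_j\ll L$. Differentiating $\phi_j(\zeta(w),\bar w)=0$ and using \eqref{pde} we get
$$
\lambda_j\Psi_j=-q_j\,\zeta'\,(\zeta-w)^2.
$$
If $q_1\not\equiv0$, shrink $J$ so that $|q_1|\gg1$. Then $\zeta'\ll L$, and by \eqref{pde} and Cauchy's estimates in $z$ also $q_j'\ll L$. So
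$$
\Psi_2=\kappa\Psi_1,\qquad\kappa'\ll L,
$$
where $\kappa=\lambda_1q_2/(\lambda_2q_1)$ is continuous on $\overline\Omega$. If $q_1\equiv0$ then $\Psi_1\equiv0$, and the same holds with $\kappa=0$ after interchanging the indices. In both cases $\Psi_2'-\kappa\Psi_1'\ll L^2$. Since $\partial_zU_j$ vanishes at $(\zeta(w),\bar w)$, we have $\Psi_j'(w)=\overline{\phi_j(\bar w,\zeta(w))}$. Therefore
\begin{align}
\label{almost}
\phi_2(z,\zeta(\bar z))-\overline{\kappa(\bar z)}\,\phi_1(z,\zeta(\bar z))\ll\log^2(2+1/y)\qquad(\bar z\in\Omega).
\end{align}

Fix an interior point $b_0$ of $J$, put $\kappa_0=\overline{\kappa(b_0)}$, and let $g\in G$. Applying Lemma \ref{shah} to intervals shrinking to $b_0$ we obtain $z_k\to b_0$ with $\xi_0p_{z_k}\to\xi_0g$. Evaluate \eqref{almost} at $p_{z_k}z$, multiply by $y_k$ and let $k\to\infty$. Since $p_{z_k}^{-1}$ tends to $\infty$ uniformly on $\overline D$, we get
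$$
\phi_{u_2\circ g}(\cdot,\infty)=\kappa_0\,\phi_{u_1\circ g}(\cdot,\infty).
$$
As $g$ is arbitrary, $\phi_2=\kappa_0\phi_1$ on $\HH\times\partial\HH$, and by the maximum principle on $\Xi$. Applying $\partial_w$ gives $\lambda_2U_2=\kappa_0\lambda_1U_1$, which is impossible. This proves the density.

For the second assertion, let $z_0$ be a point where $|u_1|$ is maximal. The curve $\{\phi_1=0\}$ contains $(\gamma z_0,\gamma z_0)$ for all $\gamma\in\Gamma_1$. By Lemma \ref{proper} it is not proper over the first factor, so $\phi_1$ has a zero on $\HH\times\partial\HH$. By Lemma \ref{nonzero} and Hurwitz's theorem, the set of $b$ for which $\phi_1(\cdot,b)$ has a zero is open. It therefore meets our dense set, and Proposition \ref{p2} is proved.

\section{Limits of the curve}
\label{limits}

In this section we prove Proposition \ref{p3}. For $\xi=(\Gamma_1g_1,\Gamma_2g_2)\in X$ put $u_j^\xi=u_j\circ g_j$. Let $Z$ be the set of $\xi$ for which these two forms are proportional. It is closed and $G$-invariant, and $\xi_0\notin Z$. Call $\xi$ \emph{regular} if the two functions $\phi_{u_j^\xi}(\cdot,\infty)$ have no common zero. Proposition \ref{p2}, applied to the forms $u_j^\xi$, shows that $\xi G$ contains a regular point whenever $\xi\notin Z$.

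For a curve $Y$ write $Y(g,g')=\{(z,z'):(gz,g'z')\in Y\}$. We call $(\xi,\xi',Y)$ a \emph{limit triple} if $Y$ is a curve and there are $g_k,g_k'\in G$ with
\begin{align}
\label{triple}
\begin{gathered}
\xi_0g_k\to\xi,\qquad\xi_0g_k'\to\xi',\qquad C(g_k,g_k')\to Y,\\
g_k^{-1}g_k'i\to\infty,\qquad g_k'^{-1}g_ki\to\infty.
\end{gathered}
\end{align}
Here $\infty$ is the boundary point. By \eqref{split}, along a subsequence $U_j(g_kz,g_k'z')$ converges to a function
$$
F_j(z,z')=f_j(z)+\overline{\tilde f_j(z')},\qquad f_j'=\phi_{u_j^\xi}(\cdot,\infty),\quad\tilde f_j'=\phi_{u_j^{\xi'}}(\cdot,\infty),
$$
which vanishes on $Y$.

A limit triple can be \emph{recentred} as follows. Let $(z_k,z_k')\in Y$, and suppose that one of the sequences $\xi p_{z_k}$, $\xi'p_{z_k'}$ converges. By Proposition \ref{p1}, whose conclusion passes to the limit in \eqref{triple}, the other is relatively compact. So a subsequence of the limit triples $(\xi p_{z_k},\xi'p_{z_k'},Y(p_{z_k},p_{z_k'}))$ converges. By a diagonal argument its limit is again a limit triple.

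We next study the projections. For a compact set $K\subset\Gamma_1\backslash\HH$ we claim that there is $\eta>0$ with the following property. For each $(z,z')\in C$ with $z$ over $K$ there is $\rho\in[1,2]$ such that
\begin{align}
\label{box}
|U_1|\geq\eta\quad\text{on}\quad D(z,\eta)\times\partial D(z',\rho).
\end{align}
Suppose that this fails at $(z_k,z_k')$ with $\eta=1/k$. By Proposition \ref{p1} both points lie over a compact set, and a subsequence of $U_1(p_{z_k}z,p_{z_k'}z')$ converges to some $F$. We have $F(i,\cdot)\not\equiv0$. This follows from the second part of Lemma \ref{nonzero} if $d(z_k,z_k')$ is bounded, and from the first part and \eqref{split} if it tends to infinity. Choosing $\rho$ so that $F(i,\cdot)$ has no zero on $\partial D(i,\rho)$ we reach a contradiction.

The bound \eqref{box} passes to the function $F_1$ of any limit triple, with $\eta$ locally uniform in $z$. It also holds with the factors interchanged. If $D$ is a disc of radius $\eta/2$, it confines the connected component through $(z,z')$ of the part of the curve over $D$ to $D\times D(z',\rho)$. We have obtained the following.

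\begin{lemma}
\label{cover}
Let $Y'$ be $C$, or a curve contained in the curve of a limit triple, and let $\pi:Y'\to\HH$ be either projection. Every point of $\HH$ is the centre of a disc $D$ such that each connected component of $\pi^{-1}(D)$ is a finite branched covering of $D$. In particular $\pi$ is surjective, and if it is a local homeomorphism then it is a covering map.
\end{lemma}

Suppose that $\xi$ is regular. At each point of $Y$ one of the derivatives $\partial_zF_j$ is non-zero. So the second projection of $Y$ is a local homeomorphism, and hence a covering of the simply connected space $\HH$.

Suppose instead that $\xi'\in Z$, say $u_1^{\xi'}=\kappa u_2^{\xi'}$. Then $\lambda_1=\lambda_2$, and $F_1-\kappa F_2$ depends only on $z$. It vanishes on $Y$, and therefore everywhere by surjectivity. So $u_1^\xi=\kappa u_2^\xi$ by Lemma \ref{nonzero}. We record both observations.

\begin{lemma}
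\label{graph}
Let $(\xi,\xi',Y)$ be a limit triple. If $\xi\notin Z$ then $\xi'\notin Z$. If $\xi$ is regular, then $Y$ is a disjoint union of graphs $\{z=\psi(z')\}$ of antiholomorphic maps $\psi:\HH\to\HH$.
\end{lemma}

Now we construct a limit triple with $\xi\notin Z$. Let $O\subset X\setminus Z$ be a compact neighbourhood of $\xi_0$ which is invariant under the rotations about $i$, and put $T=\{gi:\xi_0g\in O\}$. By Lemma \ref{shah} the set $T$ accumulates at every real point. Suppose that $d(z,z')$ is bounded on the part of $C$ with $z\in T$. Then the fibres of the first projection over $T$ are finite. By Lemma \ref{cover} the set of points with finite fibre is open and closed, so all fibres are finite and the projection is proper. This contradicts Lemma \ref{proper}. Hence there are $(z_k,z_k')\in C$ with $z_k\in T$ and $d(z_k,z_k')\to\infty$. Choose $g_k$, $g_k'$ sending $i$ to $z_k$, $z_k'$ respectively, and sending the upward direction at $i$ to the direction of the other point. By Proposition \ref{p1} a subsequence gives a limit triple with $\xi\in O$.

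We will recentre this triple three times, each time choosing the points by Lemma \ref{shah} and the surjectivity of the projections. We keep the notation $(\xi,\xi',Y)$ for the result of each step.

First recentre so that $\xi p_{z_k}$ tends to a regular point of $\xi G$. By Lemma \ref{graph} the new curve contains a graph $\{z=\psi(z')\}$, and $\xi'\notin Z$.

Secondly, recentre at points $(\psi(z_k'),z_k')$ for which $\xi'p_{z_k'}$ tends to a regular point. The maps $\psi_k=p_{\psi(z_k')}^{-1}\circ\psi\circ p_{z_k'}$ fix $i$, so a subsequence converges to an antiholomorphic self-map of $\HH$. We again call it $\psi$. Its graph lies in the new curve, and hence
$$
f_j(\psi(z'))+\overline{\tilde f_j(z')}=0\qquad(j=1,2).
$$
Since $\tilde f_1'$ and $\tilde f_2'$ have no common zero, $\psi$ has no critical point. By Lemma \ref{cover}, applied to the first projection of the graph, $\psi$ is a covering. So it is an orientation reversing isometry.

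Finally, recentre at points $(\psi(z_k'),z_k')$ for which $\xi'p_{z_k'}$ converges and $z_k'$ tends to a real point different from $\psi^{-1}(\infty)$. The isometries $\psi_k$ fix $i$, and $\psi_k^{-1}(\infty)\to\infty$. So they converge to $r$.

We now have a limit triple whose curve contains the graph of $r$, so that $f_1(z)+\overline{\tilde f_1(rz)}=0$. If $V$ is the extension of $u_1^{\xi'}$, then that of $u_1^{\xi'}\circ r$ is $\overline{V(rz,rz')}$. Thus the derivative of the last identity says that $\phi_v(\cdot,\infty)=0$ for $v=u_1^\xi+u_1^{\xi'}\circ r$. By Lemma \ref{nonzero} we get $v=0$.

Take $g_k$, $g_k'$ as in \eqref{triple} for this triple, and choose $\gamma_k,\gamma_k'\in\Gamma_1$ with $\gamma_kg_k\to g$ and $\gamma_k'g_k'\to g'$. We have shown that $u_1\circ g=-u_1\circ g'r$. So the isometries
$$
h_k=\gamma_k'^{-1}g'rg^{-1}\gamma_k
$$
satisfy $u_1\circ h_k=-u_1$ and $g_k'^{-1}h_kg_k\to r$. The assertions of Proposition \ref{p3} follow from this and \eqref{triple}, because $Y$ contains the graph of $r$.

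\section{Isolation of the graph of a symmetry}
\label{isolation}

It remains to prove Proposition \ref{p4}. Let $V_k$ be the extension of $v_k=u_1\circ g_k$, and consider the holomorphic function
$$
\Phi_k(z)=U_1(g_kz,h_kg_kz)=V_k(z,m_kz).
$$
Our main task is to show that $\Phi_k\equiv0$ for large $k$.

Since $v_k\circ m_k=-v_k$ we have $V_k(\zeta,m_kz)=-V_k(z,m_k^{-1}\zeta)$, and therefore
$$
\Phi_k'(z)=\phi_{v_k}(z,m_kz)-\phi_{v_k}(z,m_k^{-1}z).
$$
As $m_k^{\pm1}i\to\infty$, the maps $m_k^{\pm1}$ tend to $\infty$ uniformly on $\{z\in\HH:|z|\leq R\}$ for each $R\geq2$. Integrating \eqref{pde} along the vertical ray above $z_1$ and using \eqref{lip}, we get
$$
\phi_{v_k}(z,z_1)-\phi_{v_k}(z,\infty)\ll\frac{\log(|z_1|/y)}{|z_1|}\qquad(|z|\leq R,\ |z_1|\geq2R).
$$
So $\Phi_k'(z)=o(1)\log(2R/y)$ uniformly for $|z|\leq R$, and this bound is integrable in $y$. Also $\Phi_k(i)\to0$ by \eqref{lip} and Proposition \ref{p3}. Hence for large $k$ the function $\Phi_k$ extends continuously to the closed half disc $|z|\leq R$, and it tends to zero there uniformly.

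For $\zeta\in\HH$ put $g=g_kp_\zeta$, $g'=h_kg_kp_\zeta r$ and $C_k(\zeta)=C(g,g')$. In these coordinates the graph of $h_k$ becomes the graph of $r$, and $U_1(gz,g'rz)=\Phi_k(p_\zeta z)$. The points $g^{-1}g'i=p_\zeta^{-1}m_k\zeta$ and $g'^{-1}gi=rp_\zeta^{-1}m_k^{-1}\zeta$ tend to $\infty$ in two situations: when $k\to\infty$ with $|\zeta|\leq3$, and when $k$ is large and fixed and $\zeta$ tends to a point of $[-1,1]$. In both, if $u_1\circ g\to v$, then \eqref{split} takes the form
\begin{align}
\label{model}
U_1(gz,g'z')\longrightarrow f(z)-f(rz')+c,\qquad f'=\phi_v(\cdot,\infty),\quad c=\lim\Phi_k(\zeta).
\end{align}

By Proposition \ref{p2} we can fix a regular point $\xi_*=\xi_0g_*$ such that $\phi_{u_1\circ g_*}(\cdot,\infty)$ has a zero. Remove from $\HH$ a $\Gamma_1$-invariant family of open horoballs with disjoint closures, one at each cusp, and call the remaining set $\mathcal T$. (If there are no cusps then $\mathcal T=\HH$.) We take the horoballs so small that the interior of $\mathcal T$ contains $g_*i$ and all the points $g_k(x+i)$ with $|x|\leq1$.

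The quotient $\Gamma_1\backslash\mathcal T$ is compact. So by Lemma \ref{nonzero} there is $\varepsilon>0$ such that, whenever $g\in G$ and $gi\in\mathcal T$, a primitive $f$ of $\phi_{u_1\circ g}(\cdot,\infty)$ is injective on $D(z_f,2\varepsilon)$ for some $z_f\in D(i,1)$. Define
$$
E_k(\zeta)=\max_{d(z,i)\leq1}\dist\bigl((z,rz),C_k(\zeta)\bigr).
$$
This is continuous in $\zeta$. By Proposition \ref{p3} we have $E_k(x+i)\to0$ uniformly for $|x|\leq1$.

\begin{lemma}
\label{shadow}
For large $k$ we have $E_k(\zeta)<\varepsilon$ for all $\zeta=x+iy$ with $|x|\leq1$, $y\leq1$ and $g_k\zeta\in\mathcal T$.
\end{lemma}

\begin{proof}
Join $x+i$ to $\zeta$ vertically, and replace each chord of a horoball by the shorter arc of its boundary circle. This gives a path in $g_k^{-1}\mathcal T\cap\{|z|\leq3\}$. So if the lemma fails, then for infinitely many $k$ there is a point $\zeta_k$ in this set with $E_k(\zeta_k)=\varepsilon$. Along a subsequence \eqref{model} holds with $c=0$, and $C_k(\zeta_k)$ converges to a curve $Y\subset\{f(z)=f(rz')\}$ with
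$$
\max_{d(z,i)\leq1}\dist((z,rz),Y)=\varepsilon.
$$
Hence $Y$ meets the open set where $z,rz'\in D(z_f,2\varepsilon)$. By injectivity of $f$, its part in this set lies on the graph of $r$. As $Y$ has pure dimension one, it contains that graph. Then the maximum above is zero, a contradiction.
\end{proof}

Suppose now that $\Phi_k\not\equiv0$ for infinitely many $k$, and fix such a $k$ which is large. By the reflection principle $\Phi_k$ cannot vanish on all of $(-1,1)$, so it has no zero on some closed subinterval. By Lemma \ref{shah} there are $\zeta_n$ tending to a point of this subinterval with $\xi_0g_kp_{\zeta_n}\to\xi_*$. For large $n$ we have $g_k\zeta_n\in\mathcal T$, and so $E_k(\zeta_n)<\varepsilon$. By Proposition \ref{p1} a subsequence of the curves $C_k(\zeta_n)$ yields a limit triple $(\xi_*,\xi_k',Y_k)$. By \eqref{model} we have
$$
f(z)-f(rz')+c_k=0\quad\text{on }Y_k.
$$
Here $f$ is a primitive of $\phi_{u_1\circ g_*}(\cdot,\infty)$, which does not depend on $k$, and $c_k\neq0$. Moreover $Y_k$ contains a point with $z,rz'\in\overline{D(z_f,\varepsilon)}$. By Lemma \ref{graph} this point lies on a graph $\{z=\chi_k(rz')\}$, where $\chi_k:\HH\to\HH$ is holomorphic and
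\begin{align}
\label{abel}
f\circ\chi_k=f-c_k.
\end{align}

Now let $k\to\infty$, so that $c_k\to0$. A subsequence of the $\chi_k$ converges to a map $\chi$ with $f\circ\chi=f$, which sends some point of $\overline{D(z_f,\varepsilon)}$ into this closed disc. By injectivity $\chi$ is the identity near that point, and hence everywhere. Let $z_0$ be a zero of $f'$, which exists by the choice of $\xi_*$. From \eqref{abel} we get $f'(\chi_k(z_0))\chi_k'(z_0)=0$. Since $\chi_k'(z_0)\to1$, $\chi_k(z_0)\to z_0$, and the zeros of $f'$ are isolated, we have $\chi_k(z_0)=z_0$ for large $k$. Then \eqref{abel} gives $c_k=0$, which is a contradiction. This establishes the following.

\begin{lemma}
\label{vanish}
For all large $k$ the function $U_1$ vanishes on the graph of $h_k$.
\end{lemma}

Finally take $\zeta=i$ in \eqref{model} and let $k\to\infty$. For large $k$ and any $z'$ with $rz'\in D(z_f,\varepsilon)$, the function $z\mapsto U_1(g_kz,h_kg_krz')$ is injective on $D(z_f,\varepsilon)$. By Lemma \ref{vanish} its only zero there is $z=rz'$. On the other hand $C_k(i)$ meets the open set where $z,rz'\in D(z_f,\varepsilon)$, by Lemma \ref{shadow}. So the irreducible curve $C$ has an open piece in common with the graph of $h_k$, and the two are equal. This proves Proposition \ref{p4}.

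\begin{thebibliography}{GRS}

\bibitem[B]{B} E. Bishop, \emph{Conditions for the analyticity of certain sets}, Michigan Math. J. \textbf{11} (1964), 289--304.

\bibitem[BR]{BR} J. Bourgain and Z. Rudnick, \emph{On the nodal sets of toral eigenfunctions}, Invent. Math. \textbf{185} (2011), 199--237.

\bibitem[GRS]{GRS} A. Ghosh, A. Reznikov and P. Sarnak, \emph{Nodal domains of Maass forms I}, Geom. Funct. Anal. \textbf{23} (2013), 1515--1568.

\bibitem[HM]{HM} O. H. Hald and J. R. McLaughlin, \emph{Inverse nodal problems: finding the potential from nodal lines}, Mem. Amer. Math. Soc. \textbf{119} (1996), no. 572.

\bibitem[I]{I} H. Iwaniec, \emph{Spectral methods of automorphic forms}, 2nd ed., Grad. Stud. Math. 53, Amer. Math. Soc., 2002.

\bibitem[JM]{JM} C. Judge and S. Mondal, \emph{Geodesics and nodal sets of Laplace eigenfunctions on hyperbolic manifolds}, arXiv:1601.05697.

\bibitem[J]{J} J. Jung, \emph{Sharp bounds for the intersection of nodal lines with certain curves}, J. Eur. Math. Soc. \textbf{16} (2014), 273--288.

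\bibitem[KS]{KS} B. Kr\"otz and H. Schlichtkrull, \emph{Holomorphic extension of eigenfunctions}, Math. Ann. \textbf{345} (2009), 835--841.

\bibitem[M]{M} J. R. McLaughlin, \emph{Inverse spectral theory using nodal points as data---a uniqueness result}, J. Differential Equations \textbf{73} (1988), 354--362.

\bibitem[O]{O} F. W. J. Olver, \emph{Asymptotics and special functions}, Academic Press, 1974.

\bibitem[R]{R} M. Ratner, \emph{Raghunathan's topological conjecture and distributions of unipotent flows}, Duke Math. J. \textbf{63} (1991), 235--280.

\bibitem[S]{S} N. A. Shah, \emph{Limit distributions of expanding translates of certain orbits on homogeneous spaces}, Proc. Indian Acad. Sci. Math. Sci. \textbf{106} (1996), 105--125.

\bibitem[TZ]{TZ} J. A. Toth and S. Zelditch, \emph{Nodal intersections and geometric control}, arXiv:1708.05754.

\bibitem[T]{T} P. Tukia, \emph{Differentiability and rigidity of M\"obius groups}, Invent. Math. \textbf{82} (1985), 557--578.

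\bibitem[WX]{WX} X. Wu and X. Xiao, \emph{Uniform restriction lower bounds and nongeodesic common nodal curves in integrable systems}, arXiv:2610.23836.

\end{thebibliography}

\end{document}
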